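\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Periodic maps fixing a surface]{Symplectic Calabi--Yau $4$-manifolds with a periodic map fixing a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic $4$-manifold with $c_1=0$ and $b_1=0$ is diffeomorphic to the K3 surface if a non-trivial periodic symplectomorphism fixes a surface. The same holds if it has a finite group of symplectomorphisms whose order does not divide $443520$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a single periodic symplectomorphism can force a symplectic $4$-manifold to be diffeomorphic to the K3 surface. The precise statement is theorem 1.2. All $4$-manifolds are connected and all group actions are faithful.

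\begin{definition}
A \emph{symplectic K3 manifold} is a closed symplectic $4$-manifold $(X,\omega)$ with $b_1(X)=0$ and $c_1(X)=0$ in $H^2(X,\mathbf Z)$.
\end{definition}

It is a well-known open question whether every such manifold is diffeomorphic to the K3 surface [Do], [Li]. It has the homology of the K3 surface [MS], [Ba], [Li], but it is not even known to be simply connected.

Many complex K3 surfaces have a periodic automorphism fixing a curve. The double plane branched along a sextic is the first example, and there are examples of each prime order up to $19$ [AST]. We answer the question for all symplectic K3 manifolds with a symmetry of this kind.

\begin{theorem}
Let $G$ be a finite group of symplectomorphisms of a symplectic K3 manifold $X$. Assume one of the following:
\begin{enumerate}
\item Some $g\ne1$ in $G$ fixes a surface pointwise.
\item $|G|$ does not divide $2^7\cdot3^2\cdot5\cdot7\cdot11\,(=443520)$.
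\end{enumerate}
Then $X$ is diffeomorphic to the K3 surface.
\end{theorem}

For instance, (2) applies to every group of order $256$, $27$, $25$ or $13$.

The closest earlier work is due to Chen. He proposed to prove that a symplectic $4$-manifold with $c_1=0$ is standard if it has a finite symmetry group whose resolved quotient is rational or ruled. He carried this out for $b_1>0$ and left the case $b_1=0$ open [Ch2], [Ch3]. Theorem 1.2 settles that case for all actions which are not pseudofree, that is, which have a non-isolated fixed point. Chen and Kwasik [CK] restricted the groups which can act, and Jo and Park [JP] bounded the index and the singularities of symplectic orbifolds with torsion canonical class. These results do not determine the smooth structure of $X$.

We do not settle Chen's problem for pseudofree actions. For a map of prime order $p$ with rational resolved quotient, the cases left open are $p=3,5,7,11$ with exactly $3,4,3,2$ fixed points respectively.

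Our proof takes place on the resolved quotient $Z$, with its branch divisor $D$. Li and Ning [LN] studied such pairs in log Kodaira dimension $-\infty$, whereas here a multiple of $K_Z+D$ is effective. As in the holomorphic classification [AST], we start from an invariant isotropic class. In the symplectic setting this class need not move in a pencil. For odd order we use it instead to find a ruling of $Z$ whose fibres meet $D$ in three points. Since three points on a sphere have no moduli, the ruling produces an integrable complex structure.

Section 2 collects the tools. Section 3 deduces the theorem from propositions (3.1), (3.2) and (3.3), whose proofs occupy sections 4, 5 and 6.

\section{Some basic facts on quotients and pseudoholomorphic curves}

We write $e(\cdot)$ for the Euler number. Let $X$ be a symplectic K3 manifold.

\begin{theorem}[{[Ba], [Li]}]
A closed symplectic $4$-manifold with $c_1=0$ has signature $0$ or $-16$. If also $b_1=0$, then $b^+=3$ and $e=24$.
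\end{theorem}

Applying this to finite covers, we get $H_1(X,\mathbf Z)=0$. So $H^2(X,\mathbf Z)$ is even unimodular of signature $(3,19)$.

Let $g$ be a symplectomorphism of finite order. Since $H^1(X,\mathbf Z)=0$, the action of $\langle g\rangle$ lifts to every complex line bundle with invariant Chern class, and the lift is unique up to a character. Apply this to the trivial bundle $\det TX$. We find that $\det_{\mathbf C}(dg)$ takes the same value $\zeta(g)$ at all fixed points. If $g\ne1$ fixes a surface, then $\zeta(g)\ne1$.

Now let $g$ have prime order $p$. Its fixed set $X^g$ is a disjoint union of points and symplectic surfaces. Put $S=H^2(X,\mathbf Z)^g$ and $r=\operatorname{rank}S\ge1$. By the Lefschetz formula there is an integer $m\ge0$ with
\begin{equation}\tag{L}
r=22-(p-1)m,\qquad e(X^g)=24-pm .
\end{equation}

By the equivariant neighbourhood theorems, there is an invariant $\omega$-compatible almost complex structure $J$ which is integrable near $X^g$. Let $\nu:Z\to X/\langle g\rangle$ be the minimal resolution (cf.\ [Ch1]). Let $D\subset Z$ be the reduced divisor consisting of the images $C_i$ of the fixed surfaces and of the exceptional chains. Then $J$ induces an almost complex structure on $Z$, integrable near $D$.

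Each $A\in S\otimes\mathbf R$ descends to a class $a\in H^2(Z,\mathbf R)$ orthogonal to the chains, and $a^2=A^2/p$. Let $w$ be the descent of $[\omega]$.

The structure on $Z$ is compatible with a symplectic form $\omega_Z$. Indeed, near a fixed surface $C$ we may take as model a disc bundle in a hermitian holomorphic line bundle, with $\omega=\omega_C+i\partial\bar\partial e^s$ and $s=\log|v|^2$. We replace $e^s$ by an increasing strictly convex function of $s$, equal to $e^s$ near the boundary and to $\alpha+\beta e^{ps}$ for $s\ll0$. At an isolated fixed point we glue in a K\"ahler form of the resolution as usual. Then $[\omega_Z]-w$ is a combination of exceptional curves.

A \emph{curve} is an irreducible closed $J$-holomorphic curve. A class is \emph{effective} if it is a possibly empty sum of curves. It is \emph{nef} if it is non-negative on all curves. Curves on $Z$ not contracted by $\nu$ lift to $X$, so $w$ is nef. For $L\in H^2(Z,\mathbf Q)$ we put $\chi(L)=1+(L^2-K_Z\cdot L)/2$.

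\begin{lemma}
Assume that $X^g\ne\emptyset$ and $\zeta(g)\ne1$. Then $-K_Z=\Delta$ in $H^2(Z,\mathbf Q)$, where $\Delta$ is a divisor with support $D$ and coefficients in $(0,1)\cap\frac1p\mathbf Z$. The coefficient of $C_i$ is $1-1/p$. The manifold $Z$ is rational, and $S$ has signature $(1,r-1)$.
\end{lemma}

\begin{proof}
The statements on $\Delta$ are the ramification and discrepancy formulas, since no singular point of the quotient is Du Val. Thus $K_Z\cdot\omega_Z<0$. As $b_1(Z)=0$, the manifold $Z$ is rational by [Liu], [OO].
\end{proof}

In the rest of this section we keep the assumptions of (2.2). The classes $w$ and $[\omega_Z]$ lie in the same component of the positive cone, which we call the forward cone. Two classes in its closure intersect non-negatively.

\begin{theorem}
Let $Z$ be a rational symplectic $4$-manifold with any compatible almost complex structure.
\begin{enumerate}
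\item {\rm([Ta2], [LL]; see [Zh, section 2])} If $L$ is integral and $\chi(L)\ge1$, then $L$ or $K_Z-L$ is effective.
\item {\rm([LZ], [Zh])} Let $F$ be a nef integral class with $F^2=0$ and $K_Z\cdot F=-2$. Then the effective divisors of class $F$ are the fibres of a continuous map $Z\to S^2$. Each fibre is a tree of embedded spheres. Only finitely many are reducible, and away from them the map is a smooth $S^2$-bundle.
\end{enumerate}
\end{theorem}

We call a class $F$ as in (2.3)(2) a \emph{ruling class}.

It will be enough to contract curves numerically. A $(-1)$-curve is a curve $E$ with $E^2=K\cdot E=-1$. To \emph{contract} it means to replace the lattice by $E^\perp$, the class $K$ by $K-E$, and every other curve $\Gamma$ by $\Gamma+\mu E$, where $\mu=\Gamma\cdot E$. This increases $\Gamma^2+K\cdot\Gamma$ by $\mu(\mu-1)$ and $\Gamma\cdot\Gamma'$ by $\mu\mu'$. So distinct curves still intersect non-negatively, we still have $\Gamma^2+K\cdot\Gamma\ge-2$, and the operation can be repeated.

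We call the result a \emph{model} $W$ of $Z$. Its lattice $\Lambda_W\subset H^2(Z,\mathbf Z)$ is unimodular, and
$$H^2(Z,\mathbf Z)=\Lambda_W\oplus\bigoplus\mathbf Z\varepsilon_j,\qquad K_Z=K_W+\sum\varepsilon_j,\qquad \varepsilon_j^2=-1 .$$
The classes $\varepsilon_j$ and the curves of $W$ are non-zero effective classes on $Z$. A class which is nef on $W$ is nef on $Z$.

\section{Reduction of the main theorem to three propositions}

In the following propositions we make this assumption:
\begin{itemize}
\item[(H)] $g$ has prime order $p$, it has more than four fixed points (possibly infinitely many), and $\zeta(g)\ne1$.
\end{itemize}
For $p=2$ there is then no isolated fixed point, so $D=-2K_Z$.

\begin{proposition}
Assume {\rm(H)} and that $p$ is odd. Then one of the following holds:
\begin{enumerate}
\item $S$ contains a class $A$ with $A^2=0$ and $A\cdot S=\mathbf Z$.
\item $S$ is isotropic and $g$ fixes a surface of genus at least $2$.
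\item $p=5$, $r=2$, and $X^g$ consists of a surface of genus $2$ and a point of type $\frac15(1,2)$.
\end{enumerate}
\end{proposition}

\begin{proposition}
Assume {\rm(H)}. If $p$ is odd, then $Z$ has a ruling class $F$ with $D\cdot F=3$. If $p=2$ and $r\ge2$, then $Z$ has a ruling class $F$ with $D\cdot F=4$.
\end{proposition}

\begin{proposition}
If $Z$ has a ruling class as in {\rm(3.2)}, then $X$ is orientation-preservingly diffeomorphic to a complex surface.
\end{proposition}

\begin{proof}[Proof that {\rm(3.1), (3.2)} and {\rm(3.3)} imply {\rm(1.2)}]
We first show that (H) forces $X$ to be standard. If $p=2$ and $r=1$, then $Z=\mathbf{CP}^2$ and $D$ is a smooth symplectic sextic. It is isotopic to a complex sextic by [ST], so $X$ is diffeomorphic to a double plane. (This case is noted in [Ch1].)

In the other cases $X$ is diffeomorphic to a complex surface $X'$ by (3.2) and (3.3). The surface $X'$ is K\"ahler because $b_1=0$, so $K_{X'}$ is a Seiberg--Witten basic class. By [Ta1], the only basic class of $X$ is $0$. Hence $X'$ is a K3 surface. Assertion (1) follows, because an element fixing a surface has a power satisfying (H).

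For (2), suppose that $X$ is not diffeomorphic to the K3 surface. By (1), every $g\ne1$ has a finite fixed set. Let $g$ have prime order $p$ and $n>0$ fixed points. If $\zeta(g)\ne1$, then $p$ is odd and $n\le4$, since (H) fails. If $\zeta(g)=1$, then $Z$ is again a symplectic K3 manifold. Thus $24=e(Z)=(24-n)/p+np$, that is, $n=24/(p+1)$. By (L) and $r\ge1$, we obtain
$$(p,m)=(2,8),\ (3,6),\ (3,7),\ (5,4),\ (7,3),\ (11,2).$$

Let $h$ have order $p^k$ and a fixed point, and let $g$ be a power of $h$ of order $p$. The eigenvalues of $h$ on $S^\perp$ are primitive $p^k$-th roots of unity, so $p^{k-1}$ divides $m$. Thus $p^k$ divides $16$ or is one of $3,9,5,7,11$. We exclude two cases, using the fact that $K^2+e$ is divisible by $12$ on the minimal resolution of $X/\langle h\rangle$.

Suppose that $h$ has order $16$ and $\zeta(h)=1$. Then $K^2=0$. The free part of the quotient has Euler number $(24-8)/16=1$, and each exceptional chain has even Euler number. So $e$ is odd, a contradiction.

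Suppose that $h$ has order $9$ (compare [Og, proposition 5.1] for holomorphic maps). Then $\zeta(h^3)=1$, and $h$ fixes $j=3$ or $6$ of the six fixed points of $h^3$. The other points give $(6-j)/3$ singularities of type $A_2$. If $\zeta(h)=1$, the $j$ points are of type $A_8$, and $K^2+e=8+8j$. Otherwise they are of type $\frac19(1,2)$, and $K^2+e=-2j+(8+2j)=8$. Neither number is divisible by $3$.

Finally let $P$ be a Sylow $p$-subgroup of $G$, and let $s$ be the largest order of a stabilizer $P_x$. Each $P_x\subset U(2)$ acts freely on $S^3$. So it is cyclic, or it is a generalized quaternion group contained in $SU(2)$. By the above, $s\le16$ for $p=2$, $s\le p$ for $p=3,5,7,11$, and $s=1$ otherwise. The size of every $P$-orbit is divisible by $|P|/s$, so $|P|/s$ divides $e(X)=24$. Hence $|G|$ divides $2^7\cdot3^2\cdot5\cdot7\cdot11$.
\end{proof}

\section{The invariant lattice}

\begin{proof}[Proof of {\rm(3.1)}]
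Let $X^g$ consist of $n$ points and $k$ surfaces, of genera $g_i$, and put $\gamma=\sum(g_i-1)$. Over $\mathbf Z_p$, the module $H^2(X)$ is a sum of $t$ trivial, $b$ regular and some cyclotomic modules. Then $r=t+b$ and $S^*/S\simeq(\mathbf Z/p)^b$. By Smith theory ([Ed, section 2], where only $H_1(X,\mathbf Z)=0$ is needed), we have $n+2k=t+2$.

An even indefinite lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least $3$ [Ni, corollary 1.13.5]. So (1) holds if $t\ge3$. We may thus assume that $n+2k\le4$. Then $k\ge1$ by (H), and $n\le2$. By (L) we have $24-pm=n-2\gamma\le4$. This leaves
$$p=3,\ r\in\{2,4,6,8\};\qquad (p,r)=(5,2),\ (5,6),\ (7,4),\ (11,2).$$

For an isolated fixed point $x$, let $l_x\le p-2$ be the length of its chain, and let $\Delta_x$ be the part of $\Delta$ on this chain. Put $\delta_x=l_x+\Delta_x^2<l_x$. We have $C_i^2=p(2g_i-2)$ and $\Delta^2=K_Z^2=10-r-\sum l_x$. Therefore
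\begin{equation}\tag{N}
\frac{2(p-1)^2}{p}\,\gamma=10-r-\sum_x\delta_x .
\end{equation}
For $p=3$ one has $\delta_x=2/3$. For $p=5$ one has $\delta_x=8/5$ for the type $\frac15(1,2)$, and $\delta_x=-4/5$ for the type $\frac15(1,1)$.

If $(p,r)=(5,6)$, then $n-2\gamma=4$ gives $\gamma<0$, whereas (N) gives $\gamma>0$. If $(p,r)=(7,4)$, then $n=1$ and $\gamma=-1$, which again contradicts (N).

If $(p,r)=(11,2)$, then $n-2\gamma=2$, and (N) excludes $n=0$. So $n=2$, $t=2$ and $b=0$. Thus $S$ is a hyperbolic plane and (1) holds.

If $(p,r)=(5,2)$, then $n=k=\gamma=1$, and (N) gives $\delta_x=8/5$. This is (3).

Let $p=3$. Then $\gamma>0$ by (N), so it remains to see that $S$ is isotropic. For $r\ge5$ this is Meyer's theorem. For $r=2,4$, evenness gives $(-1)^{r/2}\det S\equiv1\bmod4$, where $\det S=-3^b$. If $r=2$, then $b$ is even and $S$ is isotropic. If $r=4$, then $b$ is odd, so $\det S$ is not a $3$-adic square and $S$ is isotropic over $\mathbf Q_3$. At the other primes $S$ is even unimodular of rank $4$, hence isotropic. The Hasse--Minkowski theorem now gives (2).
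\end{proof}

\section{Rulings of the quotient}

Here we prove (3.2). A ruling class satisfies $\Delta\cdot F=2$. Hence $D\cdot F\ge3$ always, and $D\cdot F=4$ if $p=2$. So we need any ruling class if $p=2$, and one with $D\cdot F\le3$ if $p$ is odd.

\begin{lemma}
Proposition {\rm(3.2)} holds in the case {\rm(3.1)(3)}.
\end{lemma}

\begin{proof}
Here $K_Z^2=6$ and $D=C+R_1+R_2$, with $C^2=10$, $K_Z\cdot C=-8$, $R_1^2=-3$ and $R_2^2=-2$. The class $F=K_Z+C$ satisfies $F^2=0$, $K_Z\cdot F=-2$, $F\cdot C=2$ and $D\cdot F=3$.

Suppose that $F\cdot E<0$ for a curve $E$. Then $E^2<0$ and $K_Z\cdot E<0$, so $E$ is a $(-1)$-curve and $F\cdot E=-1$. The classes $F-E$ and $K_Z-E$ have squares $1$ and $7$ and product $-1$. This is impossible in a hyperbolic lattice.
\end{proof}

In all remaining cases $S$ is isotropic. For $p=2$ this is because $H^2(Z,\mathbf Z)$ is unimodular and indefinite. Choose an isotropic class $A\in S$ with $\omega\cdot A>0$ as small as possible. In the case (3.1)(1), make this choice among the classes with $A\cdot S=\mathbf Z$. The minimum exists since $S$ is hyperbolic. Let $a$ be the descent of $A$, and let $u$ be the primitive integral class on the ray of $a$.

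\begin{lemma}
The class $u$ is nef. If $u\cdot D>0$, then $u$ is a ruling class as in {\rm(3.2)}.
\end{lemma}

\begin{proof}
Suppose that $A\cdot\Gamma<0$ for a curve $\Gamma$ on $X$. Let $\bar\Gamma\in S$ be the sum of the distinct curves in its orbit. Then $\bar\Gamma^2<0$. Now $\Gamma^2\ge-2$, and for odd $p$ the number $\sum_{i=1}^{p-1}\Gamma\cdot g^i\Gamma$ is even. Hence either $\bar\Gamma^2=-2$, or $\bar\Gamma^2=-2p$ and $\bar\Gamma\cdot S\subset p\mathbf Z$. In both cases the reflection in $\bar\Gamma$ preserves $S$ and its forward cone, and it decreases $\omega\cdot A$. This contradiction shows that $A$, and hence $u$, is nef.

Let $u\cdot D>0$. Then $K_Z\cdot u$ is negative and even. Suppose that $K_Z\cdot u\le-4$. Choose an integral class $v$ with $v\cdot u=-1$. For large $N$ the class $L=v+Nu$ has $\chi(L)\ge1$, but both $L$ and $K_Z-L$ are negative on $u$. This contradicts (2.3)(1). So $u$ is a ruling class. It is orthogonal to the chains, so $D\cdot u=2p/(p-1)$, which is at most $3$ for odd $p$.
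\end{proof}

This settles the case (3.1)(2), in which $D$ contains a curve of positive square. From now on we assume that $u\cdot D=0$, so that $K_Z\cdot u=0$. We contract $(-1)$-curves orthogonal to $u$ as long as possible, and we call the resulting model $W$.

\begin{lemma}
$K_W=-u$, and $\Lambda_W$ has rank $10$.
\end{lemma}

\begin{proof}
A curve of $W$ orthogonal to $u$ has negative square or is proportional to $u$. So $K_W$ is non-negative on it. Put $L=K_W+u$. Then $\chi(L)=1$. The class $K_Z-L$ projects to $-u$ on $W$, so it is not effective. Hence $L$ is effective, and its components are orthogonal to $u$. Therefore $K_W^2=K_W\cdot L\ge0$.

As $K_W\cdot u=0$, it follows that $K_W=-ku$ for an integer $k$. From $-K_W=\Delta+\sum\varepsilon_j$ we get $k\ge1$, and the effectivity of $L$ gives $k\le1$. Finally, $K^2+\operatorname{rank}=10$ on every model.
\end{proof}

We call $O\in\Lambda_W$ a \emph{section class} if $O^2=-1$ and $O\cdot u=1$. Such a class is obtained from any class of product $1$ with $u$ by adding a multiple of $u$. The lattice $\langle O,u\rangle^\perp\subset\Lambda_W$ is the negative definite lattice $E_8$. The section classes are exactly the classes
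$$O_v=O+v-\tfrac12v^2u\quad(v\in E_8),\qquad\text{and}\qquad O_v\cdot O_{v'}=-1-\tfrac12(v-v')^2 .$$
In particular, distinct section classes intersect non-negatively.

\begin{lemma}
Proposition {\rm(3.2)} holds for $p=2$.
\end{lemma}

\begin{proof}
Consider the classes $F=O+O'$, where $O,O'$ are section classes with $O\cdot O'=1$. They exist, and they satisfy $F^2=F\cdot O=F\cdot O'=0$ and $K_W\cdot F=-2$. Choose one of least $\omega_Z$-degree.

Let $\Gamma$ be a curve of $W$ with $F\cdot\Gamma<0$. Then $\Gamma^2<0$. As $-K_W$ is nef, $\Gamma$ is a section class or a $(-2)$-curve orthogonal to $u$. But $F$ is non-negative on all section classes, and the reflection in such a $(-2)$-curve would decrease the degree of $F$. So $F$ is nef.
\end{proof}

In the rest of this section $p$ is odd and $A\cdot S=\mathbf Z$. The next lemma replaces the elliptic pencil $|A|$ of the complex case by its two invariant members.

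\begin{lemma}
There are effective divisors $f_0,f_1$ on $Z$, both of class $u$, whose supports cover $D$.
\end{lemma}

\begin{proof}
Let $L_0,\dots,L_{p-1}$ be the equivariant line bundles on $X$ with Chern class $A$. On each component of $X^g$, their weights run through $\mathbf Z/p$. Give them invariant holomorphic structures near $X^g$.

The bundle $L_i/\langle g\rangle$ on $Z\setminus D$ extends to the line bundle $M_i$ on $Z$ generated by the invariant holomorphic sections. Near a chain, $M_i$ is the pull-back, modulo torsion, of the reflexive sheaf of invariant sections. It is invertible, $\nu_*M_i$ is that sheaf, and $R^1\nu_*M_i=0$ [Es, section 2].

The bundle $L_i^{p}$ descends to $X/\langle g\rangle$. So $pa$ is integral, and
$$c_1(M_i)=a-\Theta_i ,$$
where $p\Theta_i$ is an effective integral divisor supported on $D$. The part of $\Theta_i$ over a component of $X^g$ depends only on the weight of $L_i$ there. It has full support if that weight is non-zero.

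Apply the same construction to a class $B\in S$ with $A\cdot B=1$. Since $a$ is orthogonal to the components of $D$, we get an integral class whose product with $pa$ is $1$. Hence $pa=u$.

We claim that $\sum_i\chi(M_i)=2$. We have $\chi(M_i)=1+(\Theta_i^2+K_Z\cdot\Theta_i)/2$. Express the Todd numbers $1$ of $Z$ and $2$ of $X$ by Noether's formula, and use $K_X^2=p(K_Z+\Delta)^2$. Then $\sum_i\chi(M_i)-2$ equals
$$\frac12\sum_i(\Theta_i^2+K_Z\cdot\Theta_i)+\frac1{12}\Bigl(p\,e(Z)-e(X)-p(2K_Z\cdot\Delta+\Delta^2)\Bigr).$$
This is a sum of local terms. An isolated point contributes a number depending only on its type $\frac1p(1,q)$. A surface $C_i$ contributes a universal linear form in $C_i^2$ and $K_Z\cdot C_i$.

For an automorphism of order $p$ of a smooth projective surface, the same expression is the sum of the Euler characteristics of the eigensheaves of $\mathcal O$, minus $\chi(\mathcal O)$. So it vanishes. The cyclic covers of $\mathbf P^2$ branched along smooth curves of degrees $p$ and $2p$ show that the linear form is zero. On the square of the Fermat curve of degree $p$ there is an action whose fixed set consists of $p^2$ points of type $\frac1p(1,q)$. So the point terms are zero as well, and the claim follows.

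Write $c_1(M_i)=\ell+\sum n_j\varepsilon_j$ with $\ell\in\Lambda_W$. Then $\ell\cdot u=0$, so $\ell^2\le0$ and
$$\chi(M_i)=1+\tfrac12\Bigl(\ell^2-\sum n_j(n_j-1)\Bigr)\le1 .$$
By the claim, $\chi(M_i)=1$ for at least two indices, say $i=0,1$.

The coefficient of each fixed surface in $\Theta_i$ is at most $1-1/p$. Hence $w\cdot(K_Z-c_1(M_i))\le-w\cdot a<0$. By (2.3)(1), $c_1(M_i)$ is the class of an effective divisor $B_i$ for $i=0,1$. Put $f_i=p(B_i+\Theta_i)$. On each component of $X^g$, at least one of $L_0,L_1$ has non-zero weight. So the supports of $f_0$ and $f_1$ cover $D$.
\end{proof}

Let $\bar f_i$ and $\bar\Delta$ be the images of $f_i$ and $\Delta$ on $W$. Each connected component of $\bar f_i$ has square $0$ and is orthogonal to $u$, so its class is a positive multiple of $u$. Therefore $\bar f_i$ is connected and is not a proper multiple of a divisor. By adjunction, it is either one curve of square $0$, or an extended Dynkin configuration of $(-2)$-curves with the usual multiplicities.

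The divisors $\bar f_0,\bar f_1$ are equal or disjoint. The divisor $\bar\Delta$ has class $u$ and is supported on them, so it is a linear combination of them. Its coefficients are less than $1$. It follows that they are disjoint, and that
$$\bar\Delta=c_0\bar f_0+c_1\bar f_1,\qquad c_0+c_1=1,\qquad c_i\in(0,1)\cap\tfrac1p\mathbf Z .$$
Since $p$ is odd, we may assume that $c:=c_1<1/2$.

\begin{lemma}
One of the following holds:
\begin{enumerate}
\item $\bar f_1$ is of type $\tilde D_n$ or $\tilde E_n$.
\item $f_1=\Gamma_0+\Gamma_1+\Gamma_2+3E$, where the $\Gamma_j$ are disjoint $(-3)$-curves and $E\not\subset D$ is a $(-1)$-curve meeting each of them once. In particular, $\bar f_1$ is of type $\tilde A_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (1) fails, so that $\bar f_1$ is reduced. We use the following remark twice. Since $f_1^2=0$, some component of $f_1$ is not $\nu$-exceptional, and its coefficient in $\Delta$ is $0$ or $1-1/p$.

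As $0<c<1/2$, the remark shows that some component of $f_1$ was contracted. Let $E$ be the last one. Contractions of disjoint curves commute, so we may assume that this is the last contraction $W'\to W$ of all. Let $\mu_j$ be the intersection numbers on $W'$ of $E$ with the other components $\Gamma_j$ of $f_1$. Since $\Delta\cdot E=1$ on $W'$, the coefficient of $E$ in $\Delta$ is $c\sum\mu_j-1$. Hence $\sum\mu_j\ge3$.

By adjunction $\mu_j\le2$, with equality only if $\bar f_1$ is irreducible. So at least three components have $\mu_j=1$. They meet pairwise on $W$, so they form all of $\bar f_1$. On $W'$ they are disjoint $(-3)$-curves, and $E$ has coefficient $3c-1$ in $\Delta$.

Suppose that a further component of $f_1$ was contracted, and let $E'$ be the last such one before $E$. At that stage $E'$ meets each of the four curves at most once, and it meets at most one $\Gamma_j$. This gives $1=\Delta\cdot E'\le c+(3c-1)<1$, a contradiction.

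So $f_1$ has just four components. Their coefficients $c,c,c,3c-1$ in $\Delta$ are less than $1/2$. By the remark, $3c-1=0$, that is, $E\not\subset D$.
\end{proof}

\begin{proof}[End of the proof of {\rm(3.2)}]
By (2.3)(1) a section class is effective, so some curve of $W$ has product $1$ with $u$. Adding a multiple of $u$ to it, we get a section class $O$ with the following property. It has product $1$ with one component $\Gamma_0$ of $\bar f_1$, of multiplicity one, and it is orthogonal to the others.

These other components span a root lattice $R\subset E_8$. For $R=A_2,D_4,D_5,D_6,E_6,E_7$, the complement $R^\perp$ is $E_6,D_4,A_3,A_1^2,A_2,A_1$ respectively (see [OS]). If $v\in R^\perp$, then $O_v$ meets the components of $\bar f_1$ in the same way as $O$. We define a class $F$ on a model $V$ as follows.

(i) Let $R$ be $D_4$, $D_5$, $D_6$, $E_6$ or $E_7$. Take a root $\beta\in R^\perp$, and put $V=W$ and
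$$F=O+O_\beta+\Gamma_0 .$$

(ii) Let $R$ be $D_7$, $D_8$ or $E_8$. Let $\Gamma_0,\dots,\Gamma_k$ be the chain from $\Gamma_0$ to the nearest trivalent vertex, and let $\Gamma',\Gamma''$ be the other neighbours of $\Gamma_k$. Put $V=W$ and
$$F=2(O+\Gamma_0+\dots+\Gamma_k)+\Gamma'+\Gamma'' .$$

(iii) In the case (5.6)(2), take roots $\beta,\beta'\in R^\perp$ whose difference is a root. Put $V=W'$, regard $\Gamma_0$ as a $(-3)$-curve on $W'$, and put
$$F=O+O_\beta+O_{\beta'}+\Gamma_0 .$$

In each case $F$ is orthogonal to all its displayed summands. So $F^2=0$, and $K_V\cdot F=-2$. In (i) and (ii), $F$ has product $1$ with one component of $f_1$, of multiplicity two, and is orthogonal to the others. Also $F\cdot f_0=2$. In (iii), $F$ is orthogonal to $\Gamma_0,\Gamma_1,\Gamma_2$, while $F\cdot E=1$ and $F\cdot f_0=3$. By (5.5) and (5.6), we therefore have $D\cdot F\le3$ as soon as $F$ is nef.

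Consider the group generated by the reflections in the $(-2)$-curves of $V$ disjoint from $f_1$. It fixes $K_V$ and the components of $f_1$, and it permutes the section classes. So it preserves all the properties above. Replace $F$ by a class of least $\omega_Z$-degree in its orbit.

Suppose that $F\cdot\Gamma<0$ for a curve $\Gamma$ of $V$. Then $\Gamma^2<0$, and $\Gamma$ is not a component of $f_1$. The class $-K_V$ is represented by $\bar f_1$ in (i) and (ii), and by $\Gamma_0+\Gamma_1+\Gamma_2+2E$ in (iii). By adjunction, $\Gamma$ is either a $(-2)$-curve disjoint from $f_1$, or a $(-1)$-curve, which in (iii) is disjoint from $E$.

The first alternative contradicts minimality. In the second, $\Gamma$ is a section class. If it is a summand of $F$, then $F\cdot\Gamma=0$. If not, it is non-negative on every summand. This contradiction shows that $F$ is nef.
\end{proof}

\section{From a ruling to a complex structure}

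Here we prove (3.3). Put $d=D\cdot F$. We call a fibre of the ruling \emph{special} unless it is irreducible and meets $D$ transversally in $d$ points.

\begin{lemma}
After replacing $(Z,D)$ by a diffeomorphic pair, there are an almost complex structure $J'$ and a smooth map $\pi:Z\to S^2$ with the following properties:
\begin{enumerate}
\item $D$ and the fibres of $\pi$ are $J'$-holomorphic.
\item Outside a finite set $\Sigma\subset S^2$, the map $\pi$ is an $S^2$-bundle whose fibres meet $D$ transversally in $d$ points.
\item Over a neighbourhood of $\Sigma$, the structure $J'$ is integrable and $\pi$ is holomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
By positivity of intersections, the map of (2.3)(2) restricts to a branched covering on each horizontal component of $D$. So there are finitely many special fibres. Let $\Phi$ be a non-empty finite union of fibres containing all of them.

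Since $J$ is integrable near $D$, we can blow up points of $D\cap\Phi$, and infinitely near points, until the total transform $T$ of $D\cup\Phi$ has simple normal crossings. Call the new symplectic manifold $\tilde Z$. The horizontal part $H$ of $T$ is then smooth, and $H\cdot F=d$.

After a small isotopy, the components of $T$ are symplectically orthogonal [Go, lemma 2.3]. A neighbourhood of $T$ is then symplectomorphic to a K\"ahler plumbing of holomorphic disc bundles. So there is a compatible $J'$ on $\tilde Z$ which is integrable near $T$ and makes $T$ holomorphic. The class $F$ is still nef, because it is represented by a fibre in $T$ and is orthogonal to the components of that fibre. Let $\pi$ be its $J'$-ruling.

For both rulings of $\tilde Z$ we have
$$e(\tilde Z)=4+\sum_b(N_b-1),\qquad e(H)=2d-\sum_b(d-h_b).$$
Here $N_b$ is the number of components of the fibre over $b$, and $h_b$ is the number of its points on $H$. All summands are non-negative. For the old ruling, the fibres in $T$ account for both sums. Hence every $J'$-fibre not in $T$ is irreducible and meets $H$ in $d$ distinct points, necessarily transversally.

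A fibre in $T$ can be blown down holomorphically to a smooth rational curve of square $0$. Such a curve has a neighbourhood biholomorphic to the product of a disc and $\mathbf P^1$. Since only one fibre passes through each point, this product structure agrees with $\pi$.

Finally we blow down, holomorphically for $J'$, the exceptional curves of $\tilde Z\to Z$. They lie in fibres. At each step the contracted sphere meets the rest of the total transform of $D$ transversally in at most two points. The diffeomorphism type of such a blow-down of a pair does not depend on the complex structure. So we recover a pair diffeomorphic to $(Z,D)$.
\end{proof}

\begin{proof}[Proof of {\rm(3.3)}]
Let $p=2$. Then $X$ is the double cover of $Z$ branched along $D$, and $d=4$. By (6.1), the composite $X\to S^2$ is a torus fibration which is holomorphic near its singular fibres. It is relatively minimal because the intersection form of $X$ is even, and $e(X)>0$. By Moishezon's theory, the total space of such a $C^\infty$-elliptic fibration is diffeomorphic to a complex elliptic surface ([Mo], [FM, chapter II]).

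Let $p$ be odd, so that $d=3$. Extend the complex structure given near $\Sigma$ to all of $S^2$. Over a disc $U\subset S^2\setminus\Sigma$, the divisor $D$ consists of three sections, which we order. Each fibre has a unique biholomorphic map to $\mathbf P^1$ sending the three points to $0,1,\infty$. These maps give a diffeomorphism $\pi^{-1}(U)\simeq U\times\mathbf P^1$.

The transition maps are locally constant M\"obius transformations. So the product complex structures glue over $S^2\setminus\Sigma$. Near $\Sigma$ the trivializations are $J'$-holomorphic by (6.1)(3). Hence the structure extends, by $J'$, to an integrable complex structure on $Z$ for which $D$ is a divisor.

In this complex surface, contract the exceptional chains to cyclic quotient singularities. The covering $X\setminus X^g\to Z\setminus D$ extends to a finite normal cover $X'$ of the contracted surface. It is smooth over the curves $C_i$. It is also smooth over the singular points, because over their links it is the universal covering.

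By the uniqueness of regular neighbourhoods and of cyclic branched covers, $X$ and $X'$ become diffeomorphic after a ball is removed around each isolated fixed point. By Cerf's theorem [Ce], the diffeomorphism extends over these balls. This completes the proof of (3.3), and of theorem 1.2.
\end{proof}

\end{document}
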